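\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[numbers]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\MMS}{\mathrm{MMS}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\rL}{\mathsf{L}}
\newcommand{\rR}{\mathsf{R}}
\newcommand{\rP}{\mathsf{P}}
\newcommand{\rH}{\mathsf{H}}
\newcommand{\rG}{\mathsf{G}}
\newcommand{\rX}{\mathsf{X}}
\newcommand{\rY}{\mathsf{Y}}
\newcommand{\cF}{\mathcal{F}}

\title{Ordinal Maximin Shares: Unboundedly Many Agents Left Behind}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $1$-out-of-$d$ maximin share (MMS) of an agent is the value she can secure by splitting indivisible goods into $d$ bundles and keeping the worst one. It has been open whether $n$ agents with additive valuations can always receive this share for $d=n+1$; the best known guarantee is $d=n+O(\log^2 n)$. We show that the answer is no, and that no constant number of extra bundles suffices. One needs $d=n+\Omega(\sqrt{\log n/\log\log n})$, even when there are only two distinct valuations. That many agents may also have to be denied their ordinary MMS, no matter who is chosen. The construction extends to chores, and it raises the lower bound on the additive gap of the bin packing configuration LP from $\Omega(\log^* n)$ to $\Omega(\sqrt{\log n/\log\log n})$. On the positive side, we show that $d=n+O(\log n\log q)$ suffices when the bundles that define the shares have at most $q$ goods.
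\end{abstract}

\section{Introduction}

When indivisible goods are divided among $n$ agents, it may be impossible to give everyone a $\frac1n$ fraction of her total value. The \emph{maximin share} (MMS) of Budish~\cite{budish} is a benchmark that takes indivisibility into account: an agent splits the goods into $n$ bundles and evaluates the worst of them. Even this benchmark cannot always be met for all agents at once~\cite{kpw}.

One response is to give every agent a fraction of her MMS. Hosseini and Searns~\cite{hs} studied another: give the full MMS to most agents and leave the others behind. They proved that any prescribed two thirds of the agents can be satisfied. It follows that all $n$ agents can receive $\MMS^{\lceil 3n/2\rceil}$, where $\MMS^d$ is the share computed with $d$ bundles.

The natural target is $d=n+1$, which corresponds to leaving a single agent behind. Budish~\cite{budish} attains it when a few goods may be added to the market. Without extra goods, closing the gap to $n+1$ was posed as an open problem in~\cite{hs}, and recent work lists it as still open~\cite{eg}. This leads to the questions of this paper:
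\begin{quote}\textit{
Does an $\MMS^{n+1}$ allocation always exist? If not, is some constant number of extra bundles enough?}
\end{quote}

\paragraph{Our Contributions.}
We answer both questions in the negative. Together with the upper bound of Feige and Grinberg~\cite{fg}, this shows that the number of extra bundles needed in the worst case is $(\log n)^{\Theta(1)}$.
\begin{itemize}
\item \textbf{Non-existence of $\MMS^{n+c}$}: For every large $n$ there is an instance with two distinct valuations and no $\MMS^{n+c}$ allocation, where $c=\Omega(\sqrt{\log n/\log\log n})$. There is also an instance in which every allocation leaves more than $c$ agents below their MMS, and an analogous instance for chores (Theorem~\ref{thm:main}).
\item \textbf{Bin packing}: Part of the same construction gives an additive gap of $\Omega(\sqrt{\log n/\log\log n})$ for the configuration LP, with at most three items per bin (Theorem~\ref{thm:bp}).
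\item \textbf{Existence for small bundles}: If the shares are attained by bundles of at most $q$ goods, then $O(\log n\log q)$ extra bundles suffice (Theorem~\ref{thm:upper}). This improves on $O(\log^2 n)$ whenever $q=n^{o(1)}$. Our counterexamples have $q=4$.
\end{itemize}
We do not improve the $O(\log^2 n)$ bound for unrestricted bundles, and our bounds do not match.

\paragraph{Related Work.}
The number of bundles known to suffice has dropped from $2n-2$~\cite{as} to $\lceil 3n/2\rceil$~\cite{hs}, $\lfloor 3n/2\rfloor$~\cite{hss}, $4\lceil n/3\rceil$~\cite{agst}, $n+O(\sqrt{n\log n})$~\cite{eg}, and finally $n+O(\log^2 n)$~\cite{fg}. Schwerdtfeger~\cite{sch} showed that $n+1$ suffices for four agents. To our knowledge, the only previous lower bound was $d>n$~\cite{kpw}. The best multiplicative approximation of MMS tends to $1$ as $n$ grows~\cite{fg2,lin}, with an error of $\Omega(1/\log n)$~\cite{fg3}.

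On the technical side, the closest work concerns bin packing, where the additive gap of the configuration LP is $O(\log n)$~\cite{hr}. A recent preprint of OpenAI~\cite{oai} showed that this gap is unbounded, and Doron-Arad~\cite{da} obtained $\Omega(\log^* n)$ with three items per bin. The result of~\cite{oai} prompted our search for a counterexample. We use no result from these two papers, but we claim no priority for the general idea of encoding a tree of nested intervals in item sizes. A bin packing gap does not by itself give an MMS counterexample, because every agent must have an \emph{integral} partition of her own. Our tree argument follows Hoffman's example in discrepancy theory (see~\cite[Section~4.3]{mat}), and the use of small type-dependent perturbations of a common valuation comes from~\cite{kpw}.

\section{Preliminaries}

Let $[k]=\{1,\dots,k\}$. An instance has $n$ agents and a finite set $M$ of goods. Agent $i$ has an additive valuation $v_i\ge0$. An allocation is a partition $(M_1,\dots,M_n)$ of $M$.

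\begin{definition}[\textbf{Ordinal maximin share}]
The share $\MMS_i^d$ is the maximum of $\min_{j\in[d]}v_i(S_j)$ over all partitions $(S_1,\dots,S_d)$ of $M$. An allocation is an \emph{$\MMS^d$ allocation} if $v_i(M_i)\ge \MMS^d_i$ for all $i$. The ordinary MMS is the case $d=n$.
\end{definition}

The share is non-increasing in $d$. For \emph{chores}, agents have additive costs, $\MMS_i^d$ is the minimum over $d$-partitions of the largest cost of a bundle, and an $\MMS^d$ allocation must cost each agent at most her share. There the relaxation takes $d<n$.

\paragraph{Ordered instances.}
An instance is \emph{ordered} if $M=[m]$ and $v_i(1)\ge\dots\ge v_i(m)$ for every $i$. Sorting each agent's values separately turns any instance into an ordered one.

\begin{lemma}[\cite{bl,bk}]\label{lem:order}
For every allocation of the sorted instance, there is an allocation of the original instance that gives each agent at least the same value.
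\end{lemma}

\section{The Non-existence of $\MMS^{n+c}$ Allocations}\label{sec:lower}

\begin{theorem}\label{thm:main}
There is a constant $\gamma>0$ such that the following holds for all sufficiently large $n$ and $c=\lfloor\gamma\sqrt{\log n/\log\log n}\rfloor$.
\begin{enumerate}
\item[(i)] Some goods instance with $n$ agents has no $\MMS^{n+c}$ allocation, and hence no $\MMS^{n+1}$ allocation.
\item[(ii)] In some goods instance with $n$ agents, every allocation gives more than $c$ agents less than their $\MMS^n$.
\item[(iii)] Some chores instance with $n$ agents has no $\MMS^{n-c}$ allocation.
\end{enumerate}
Each instance has only two distinct valuations and $O(n)$ items.
\end{theorem}

We first reduce the theorem to a statement about sets of three or four goods, and then describe the construction behind that statement. The remaining proofs are in Appendix~\ref{app:lower}.

\subsection{Reduction to Regular Sets}

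Every good will have one of seven \emph{roles} $\rL,\rR,\rP,\rH,\rG,\rX,\rY$. A set of goods is \emph{regular} if its roles, counted with multiplicity, are
\[
\rL\rR\rP,\qquad \rH\rP\rX\rY,\qquad\text{or}\qquad \rG\rX\rY .
\]
The next lemma lets additive values recognize regular sets.

\begin{lemma}\label{lem:weights}
There are a constant $0<\rho\le\frac1{20}$ and rational weights $\omega>\frac15$ for the seven roles such that every regular set has total weight $1$, and every other set $S$ has $|\omega(S)-1|\ge\rho$. The weights of $\rL,\rR,\rP$ lie in $(0.3,0.4)$.
\end{lemma}

There are two types of agents, $\tA$ and $\tB$. Type $\tau$ gives each good a rational \emph{score} $\sigma_\tau(g)$, which may be negative. A set $S$ is \emph{$\tau$-valid} if it is regular and $\sigma_\tau(S)=\sum_{g\in S}\sigma_\tau(g)\ge0$.

\begin{proposition}\label{prop:core}
Let $e\ge1$ be an integer, $D=48e$, and $d\ge(16D)^{D^2}$. There is a set $M$ of goods with roles and scores that has the following two properties.
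\begin{enumerate}
\item[(a)] For each type $\tau$, the set $M$ can be partitioned into $d$ sets that are $\tau$-valid.
\item[(b)] Let $\cF$ be a family of disjoint sets, each labeled with a type for which it is valid. If each label is used at most $\frac35d$ times, then $|\cF|<d-e$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $e=\lceil 2c/\rho\rceil$ and $D=48e=O(c)$. If $\gamma$ is small enough and $n$ is large, then $c\ge1$ and $(16D)^{D^2}\le n/2$. Apply Proposition~\ref{prop:core} with $d=n+c$, $d=n$, and $d=n-c$ in the three cases, respectively. By~(a), we have $\omega(M)=d$ and $|M|\le4d$. Take $\lceil n/2\rceil$ agents of type $\tA$ and $\lfloor n/2\rfloor$ of type $\tB$; both numbers are at most $\frac35d$. Fix a rational $\eta>0$ with $\eta\sum_{g\in M}|\sigma_\tau(g)|<\rho$ for both types.

For (i) and (ii), type $\tau$ has the positive valuation $v_\tau=\omega+\eta\sigma_\tau$. By~(a), her $\MMS^d$ is at least $1$. If the claim fails, then in either case there are $d-c$ agents who hold disjoint bundles worth at least $1$ to them. Each such bundle has weight greater than $1-\rho$. By Lemma~\ref{lem:weights}, it is either regular, and then valid for its owner, or of weight at least $1+\rho$. The total weight is at most $d$, so at most $c/\rho$ bundles are of the second kind. This leaves at least $d-c-c/\rho\ge d-e$ valid sets, contradicting~(b).

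For (iii), type $\tau$ has the cost $\omega-\eta\sigma_\tau$, so her $\MMS^d$ is at most $1$. In an $\MMS^d$ allocation, each of the $d+c$ bundles is either valid for its owner or of weight at most $1-\rho$. The weights sum to $d$, so at most $c/\rho$ bundles are of the second kind. Again at least $d-e$ bundles are valid, contradicting~(b).
\end{proof}

The same weight count shows that, in the goods instances, every optimal $d$-partition consists of regular sets. These have at most four goods.

\subsection{Overview of the Construction}

\paragraph{The line.}
The $\rL$-goods and $\rR$-goods are points on a line, and each $\rP$-good has a length. An $\rL\rR\rP$ set is valid when its two points span an interval of at least that length. If almost all points are used, a counting argument shows that every location is covered by at most about $D$ intervals. The points are arranged along a tree of nested intervals of depth $D$. Type $\tA$'s partition uses $D$ intervals that span the whole tree. Type $\tB$'s partition instead covers the tree once at each of the $D$ depths, by intervals that each cover one child of a node.

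\paragraph{Mixing the two partitions.}
Suppose that a family contains a constant fraction of type $\tA$'s spanning intervals and, at every node, an interval that covers one child. Following covered children from the root, we reach a leaf that is covered $D+\Omega(D)$ times, which is impossible. To keep the intervals of a node from being placed elsewhere, we let the scales shrink rapidly in \emph{depth-first} order. The part of the line with finer scales then consists of a few tiny clusters, and each cluster can host only $O(D)$ misplaced intervals. Hence the branching has to grow by a factor of only $O(D)$ per level, and the tree has size $2^{O(D^2\log D)}$.

\paragraph{Forcing a mixture at every node.}
The $\rH$-goods can take long $\rP$-goods off the line, but at each node only one of the two types can use them in this way. The $\rX$-goods and $\rY$-goods link all classes of $\rH$-goods and $\rG$-goods, so that every class is divided between the types in nearly the same ratio. Since each type makes up half of the agents, neither type can take over any class.

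\subsection{A Consequence for Bin Packing}

The \emph{configuration LP} puts nonnegative weights on the sets of items that fit in a unit bin, covers each item with total weight at least $1$, and minimizes the sum of the weights. The line alone gives the following gap.

\begin{theorem}\label{thm:bp}
For infinitely many $N$, there is a bin packing instance with $3N$ items of rational sizes in $(\frac14,\frac12)$ whose configuration LP has value at most $N$, while every packing needs $N+\Omega(\sqrt{\log N/\log\log N})$ bins.
\end{theorem}

\section{The Existence of $\MMS^d$ Allocations for Small Bundles}\label{sec:upper}

Our next result shows that instances with bundles of bounded size, such as those above, never need more than $O(\log n)$ extra bundles.

\begin{theorem}\label{thm:upper}
Let $q\ge2$ and $d\ge n+32\ln(q+1)\log_2(2n)$. Suppose that every agent $i$ has $d$ disjoint bundles, each with at most $q$ goods and worth at least $\MMS_i^d$ to her. Then an $\MMS^d$ allocation exists.
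\end{theorem}

The proof, given in Appendix~\ref{app:upper}, uses the checkpoint rounding of Feige and Grinberg~\cite{fg}, in the spirit of Karmarkar and Karp~\cite{kk}. We serve the last agents from the leftover goods as in~\cite{lin}. Feige and Grinberg lose $O(\log^2n)$ agents in general, and $O(q^2\log n)$ in a variant with bundles of at most $q$ goods. Our change is to combine an additive and a multiplicative slack, so that each round loses only $O(\log q)$ agents.

\section{Discussion}

Theorem~\ref{thm:main} rules out $\MMS^{n+1}$ and every other constant surplus of bundles. The surplus that is needed lies between $\Omega(\sqrt{\log n/\log\log n})$ and $O(\log^2 n)$, and it is $O(\log n)$ for bundles of bounded size. Its exact order remains open. Our instances are very large, so it is also open whether $\MMS^{n+1}$ can fail for a small number of agents, such as five.

\clearpage
\appendix
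\begin{center}\Large Appendix\end{center}

\section{Material Omitted from Section~\ref{sec:lower}}\label{app:lower}

\subsection{Proof of Lemma~\ref{lem:weights}}

Choose $\omega_\rR,\omega_\rP\in(0.3,0.35)$ and $\omega_\rX,\omega_\rY\in(0.2,0.21)$ so that these four numbers and $1$ are linearly independent over $\mathbb Q$. Put
\[
\omega_\rL=1-\omega_\rR-\omega_\rP,\qquad
\omega_\rH=1-\omega_\rP-\omega_\rX-\omega_\rY,\qquad
\omega_\rG=1-\omega_\rX-\omega_\rY .
\]
All weights exceed $\frac15$, and $\omega_\rL\in(0.3,0.4)$. A set with $n_\rL$ goods of role $\rL$, $n_\rR$ goods of role $\rR$, and so on, has weight
\begin{multline*}
(n_\rL+n_\rH+n_\rG)+(n_\rR-n_\rL)\,\omega_\rR+(n_\rP-n_\rL-n_\rH)\,\omega_\rP\\
+(n_\rX-n_\rH-n_\rG)\,\omega_\rX+(n_\rY-n_\rH-n_\rG)\,\omega_\rY .
\end{multline*}
This equals $1$ exactly when the first bracket is $1$ and the others vanish, that is, when the set is regular. Sets with more than ten goods have weight above $2$, and only finitely many multisets of roles remain. So the weights of irregular sets are bounded away from $1$. This stays true when the four chosen numbers are replaced by sufficiently close rationals and the other three are recomputed. \qed

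\subsection{Construction of the Goods}

Fix $e$, $D=48e$, and $d\ge(16D)^{D^2}$.

\paragraph{Stages.}
Take the ordered rooted tree of depth $D$ in which every node of depth $h<D$ has $k_h=(16D)^{h+1}$ children. The \emph{stages} are a special stage $*$, followed by the internal nodes of the tree in preorder. The words ``earlier'' and ``later'' for stages refer to this order. Let $K_*=D$, and let $K_u$ be the number of children of an internal node $u$. Every $K_u$ is a multiple of $D$. The sum $N=\sum_uK_u$ over all stages is at most $2D(16D)^{D(D+1)/2}$, so
\begin{equation}\label{eq:size}
40N\le(16D)^{D^2}\le d .
\end{equation}

\paragraph{Classes.}
Write $d=N+(J+1)D+D'$ with integers $J$ and $0\le D'<D$. Since $D\le N$, inequality~\eqref{eq:size} gives
\begin{equation}\label{eq:bulk}
(J-1)D\ \ge\ d-4N\ \ge\ \tfrac9{10}d .
\end{equation}
We call the indices $0,1,\dots,J+1$ \emph{classes}. Starting from class $2$, go through the stages in order and assign the next $K_u/D$ classes to stage $u$. This uses $N/D\le J-1$ classes, and stage $*$ receives only class $2$.

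\paragraph{Scales.}
Form one list of symbols by concatenating the following, in this order:
\begin{itemize}
\item $\theta_\tB(2),\ \lambda_*,\ \theta_\tA(2),\ \mu_*$;
\item for each internal node $u$ in preorder, with classes $i,\dots,j$:
\[
\theta_\tA(i),\dots,\theta_\tA(j),\ \lambda_u,\ \theta_\tB(i),\dots,\theta_\tB(j),\ \mu_u;
\]
\item for each unassigned class $i\in\{2,\dots,J\}$ in increasing order: $\theta_\tA(i),\ \theta_\tB(i)$.
\end{itemize}
Let $\varepsilon=1/(5k_{D-1})<\frac1{10}$, and give the $p$-th symbol the value $\varepsilon^p$. Thus each symbol is at most $\varepsilon$ times any symbol before it. In particular, $\theta_\tau(i+1)\le\varepsilon\theta_\tau(i)$.

We call type $\tB$ \emph{strong} at stage $*$, and type $\tA$ \emph{strong} at all other stages. The other type is \emph{weak} there. For every class $i$ of stage $u$,
\begin{equation}\label{eq:strong}
\lambda_u\le\varepsilon\theta_\tau(i)\ \text{ if $\tau$ is strong at $u$},\qquad
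\mu_u/\varepsilon\le\theta_\tau(i)<\lambda_u\ \text{ if $\tau$ is weak at $u$}.
\end{equation}

\paragraph{Goods of roles $\rL,\rR,\rP$.}
Each node $u$ has a closed interval $I_u$ with left end $z_u$. For an internal node,
\[
I_u=[\,z_u,\ z_u+(4K_u+1)\lambda_u\,],
\]
and for a leaf, $I_u=\{z_u\}$. The root has left end $\mu_*$. For an internal node $u$ and each $j=0,\dots,K_u-1$, place
\begin{center}
an $\rL$-good at $z_u+4j\lambda_u$,\qquad an $\rR$-good at $z_u+(4j+1)\lambda_u$,
\end{center}
and let the $j$-th child of $u$ have left end $z_u+(4j+2)\lambda_u$. These two goods belong to stage $u$, and we call them \emph{partners}. Stage $*$ has $D$ pairs of partners, each with its $\rL$-good at $0$ and its $\rR$-good at $5\lambda_*$.

Since $(4K_u+1)\varepsilon<1$, we have
\begin{equation}\label{eq:short}
|I_w|<\lambda_u\quad\text{whenever $w$ is a leaf or a node later than stage $u$.}
\end{equation}
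Hence the intervals of the children of $u$ are disjoint and contained in $I_u$. They also avoid the segments $[z_u+4j\lambda_u,\,z_u+(4j+1)\lambda_u]$ between partners of stage $u$. The interval of the root lies in $[\mu_*,2\mu_*]\subset(0,5\lambda_*)$.

Each stage $u$, including $*$, also has $K_u$ \emph{long} $\rP$-goods of length $5\lambda_u$ and $K_u$ \emph{short} $\rP$-goods of length $\mu_u$. For both types, an $\rL$-good at $\ell$ has score $-\ell$, an $\rR$-good at $r$ has score $r$, and a $\rP$-good of length $p$ has score $-p$. So an $\rL\rR\rP$ set is valid exactly when $r-\ell\ge p$.

\paragraph{Goods of roles $\rH,\rG,\rX,\rY$.}
Each class $i\le J$ contains $D$ goods, and class $J+1$ contains $D'$ goods. If the class is assigned to a stage, its goods have role $\rH$ and belong to that stage. Otherwise they have role $\rG$. We call the score of such a good its \emph{budget}.

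There are $D$ copies each of an $\rX$-good $X_j$ and a $\rY$-good $Y_j$ for $j\in[J]$, and $D+D'$ copies each of $X_{J+1}$ and $Y_{J+1}$. Their scores are the negatives of their \emph{costs}. Budgets and costs are as follows.
\begin{center}
\begin{tabular}{lccccc}
\toprule
 & $j=0$ & $j=1$ & $2\le j\le J$, type $\tA$ & $2\le j\le J$, type $\tB$ & $j=J+1$\\
\midrule
budget in class $j$ & $1$ & $3/2$ & $\theta_\tA(j)$ & $\theta_\tB(j)$ & $0$\\
cost of $X_j$ & & $1$ & $2\theta_\tA(j)$ & $\theta_\tB(j)/4$ & $0$\\
cost of $Y_j$ & & $1$ & $\theta_\tA(j)/4$ & $2\theta_\tB(j)$ & $0$\\
\bottomrule
\end{tabular}
\end{center}
An $\rH\rP\rX\rY$ or $\rG\rX\rY$ set is valid exactly when its budget covers its two costs and the length of its $\rP$-good, if it has one.

We call the goods of roles $\rL,\rH,\rG$ \emph{anchors}. There are $d$ anchors, and every regular set contains exactly one. The numbers of goods of each role satisfy
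\begin{equation}\label{eq:counts}
\#\rR=\#\rL,\qquad \#\rP=\#\rL+\#\rH,\qquad \#\rX=\#\rY=\#\rH+\#\rG .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:core}(a)}\label{app:partitions}

In the partition of type $\tau$, the $\rH$-goods of stage $u$ take the long $\rP$-goods of that stage if $\tau$ is strong at $u$, and the short ones otherwise. The $\rL$-goods of the stage take its other $K_u$ $\rP$-goods.

\paragraph{Sets anchored in a class.}
The goods of each class take the following $\rX$-goods and $\rY$-goods.
\begin{center}
\begin{tabular}{lccc}
\toprule
 & class $0$ & class $i\in[J]$ & class $J+1$\\
\midrule
type $\tA$ & $X_1,\ Y_{J+1}$ & $X_{i+1},\ Y_i$ & $X_{J+1},\ Y_{J+1}$\\
type $\tB$ & $X_{J+1},\ Y_1$ & $X_i,\ Y_{i+1}$ & $X_{J+1},\ Y_{J+1}$\\
\bottomrule
\end{tabular}
\end{center}
This uses every copy once. In classes $0$ and $J+1$ the cost equals the budget. In class $1$ it is at most $1+2\varepsilon<\frac32$. In a class $2\le i\le J$, by~\eqref{eq:strong}, the costs and the length add up to at most $(\frac14+2\varepsilon+5\varepsilon)\theta_\tau(i)<\theta_\tau(i)$. So all these sets are valid.

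\paragraph{Type $\tA$ on the line.}
Every $\rL$-good takes its partner. At stage $*$ the distance is $5\lambda_*$, which fits a long $\rP$-good. At a node $u$ the distance is $\lambda_u$, which fits a short one.

\paragraph{Type $\tB$ on the line.}
Fix a depth $h<D$. List the $\rL$-goods of the nodes of depth $h$ from left to right as $\ell_1,\dots,\ell_s$, with partners $r_1,\dots,r_s$. Take one $\rL$-good $\ell_0$ and one $\rR$-good $r_{s+1}$ of stage $*$; there are exactly enough for the $D$ depths. Pair $\ell_j$ with $r_{j+1}$ for $0\le j\le s$.

The pair $(\ell_0,r_1)$ spans at least $\mu_*$, so it fits a short $\rP$-good of stage $*$. Now let $\ell_j$ belong to a node $u$. If $r_{j+1}$ also belongs to $u$, the distance is exactly $5\lambda_u$. Otherwise $\ell_j+5\lambda_u$ is the right end of $I_u$, and $r_{j+1}$ lies to the right of $I_u$. In both cases the pair fits a long $\rP$-good of stage $u$. \qed

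\subsection{Proof of Proposition~\ref{prop:core}(b)}

Consider pairs that consist of an $\rL$-good at $\ell$ and an $\rR$-good at $r\ge\ell$. For a stage $u$, call such a pair \emph{$u$-long} if $r-\ell\ge5\lambda_u$ and its $\rL$-good belongs to $u$ or to a later stage.

\begin{lemma}\label{lem:line}
In any family of disjoint pairs that uses all but at most $e$ of the $\rR$-goods, there is a stage $u$ for which fewer than $K_u/5$ pairs are $u$-long.
\end{lemma}

\begin{proof}
Say that a pair \emph{crosses} a point $t$ if $\ell\le t<r$. The number of pairs that cross $t$ is the number of used $\rL$-goods in $(-\infty,t]$ minus the number of used $\rR$-goods there. If we count all goods instead, this difference is the number of partner pairs that cross $t$. That number is at most $D+1$, because the segments between partners outside stage $*$ are disjoint. Therefore
\begin{equation}\label{eq:cap}
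\text{every point is crossed by at most $D+1+e\le2D$ pairs of the family.}
\end{equation}

Suppose that every stage $u$ has at least $K_u/5$ pairs that are $u$-long. We claim that every internal node $u$ has a child $w$ and a pair that crosses every point of $I_w$ and has $\ell\in I_u\setminus I_w$.

Let $u$ have depth $h$, and consider a $u$-long pair. Its $\rL$-good belongs either to the subtree of $u$, or to the subtree of a later sibling $w'$ of $u$ or of an ancestor of $u$. There are at most $k_0+\dots+k_{h-1}$ such nodes $w'$. If $\ell\in I_{w'}$, then by~\eqref{eq:short} the pair crosses the right end of $I_{w'}$. If $\ell\in I_u$ and $\ell$ is at or beyond the left end of the last child of $u$, then $\ell$ is within $3\lambda_u$ of the right end of $I_u$, so the pair crosses that end. By~\eqref{eq:cap}, these two cases account for at most
\[
2D\,(1+k_0+\dots+k_{h-1})\ \le\ 2D\cdot\tfrac{16}{15}(16D)^h\ =\ \tfrac2{15}K_u\ <\ \tfrac15K_u
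\]
pairs. So some $u$-long pair has $\ell\in I_u$, and $z_w>\ell$ for some child $w$ of $u$. Take the first such child. Then $z_w\le\ell+4\lambda_u$ and $|I_w|<\lambda_u$, so $I_w\subset(\ell,\ell+5\lambda_u)$. This proves the claim.

Apply the claim repeatedly, starting at the root. We obtain a path $u_0,\dots,u_D$ to a leaf and $D$ pairs that all cross the point $t=z_{u_D}$. Their left ends lie in the disjoint sets $I_{u_h}\setminus I_{u_{h+1}}$, so the pairs are distinct and have $\ell>0$. In addition, at least $D/5$ pairs are $*$-long. These must have $\ell=0$ and $r=5\lambda_*$, so they also cross $t$. In total $t$ is crossed at least $\frac65D>D+1+e$ times, contradicting~\eqref{eq:cap}.
\end{proof}

Now suppose that $\cF$ is a family as in Proposition~\ref{prop:core}(b) with $|\cF|\ge d-e$. At most $e$ anchors are unused. The identities~\eqref{eq:counts} hold for the used goods, and hence for the unused ones. So \emph{at most $e$ goods of each role are unused}. For $2\le i\le J$, let $a_i$ and $b_i$ count the sets of $\cF$ that have their anchor in class $i$ and are labeled $\tA$ and $\tB$, respectively. Then $a_i+b_i\le D$.

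\begin{lemma}\label{lem:balance}
For every $2\le i\le J$, we have $a_i\le\frac34D$ and $b_i\le\frac34D$.
\end{lemma}

\begin{proof}
Among the sets of $\cF$ with anchor in class $0$, let $x$ count those that contain some $X_j$ with $j\le J$, and let $y$ count those that contain some $Y_j$ with $j\le J$.

We first bound $x+y$. At least $2D-2e$ copies of $X_1$ and $Y_1$ are used. They cost $1$ each, so they occur only in sets anchored in class $0$ or $1$, and at most one occurs in each set. Hence at least $D-2e$ sets of class $0$ contain one of them. This exhausts the budget of such a set, so its remaining good has cost $0$ and index $J+1$. Each of these sets contributes $1$ to $x+y$, and each of the at most $2e$ other sets of class $0$ contributes at most $2$. Thus
\begin{equation}\label{eq:xy}
x+y\le D+2e .
\end{equation}

Next fix $2\le i\le J$. At least $iD-e$ copies of $X_1,\dots,X_i$ are used. For type $\tau$, each of them costs at least $\theta_\tau(i)/4$, which exceeds the budget of every class after $i$. For type $\tA$, each also costs more than the budget $\theta_\tA(i)$ of class $i$. So these goods lie in sets of class $0$ (at most $x$ of them), in sets of classes $1,\dots,i-1$ (at most $(i-1)D$), or in $\tB$-labeled sets of class $i$. The symmetric argument applies to $Y_1,\dots,Y_i$. We get
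\[
b_i\ge D-x-e\qquad\text{and}\qquad a_i\ge D-y-e .
\]
Together with~\eqref{eq:xy}, this gives, for all $2\le i,j\le J$,
\[
a_i\ \le\ D-b_i\ \le\ x+e\ \le\ D-y+3e\ \le\ a_j+4e .
\]
The label $\tA$ is used at most $\frac35d$ times, so by~\eqref{eq:bulk} some $j$ has $a_j\le\frac35d/(J-1)\le\frac23D$. Hence $a_i\le\frac23D+4e=\frac34D$ for all $i$. The bound on $b_i$ is symmetric.
\end{proof}

To finish the proof, fix a stage $u$, and let $T$ be the sum of $K_{u'}$ over all earlier stages $u'$. The $2T$ $\rP$-goods of the earlier stages and the $K_u$ long $\rP$-goods of stage $u$ all have length at least $5\lambda_u$. At least $2T+K_u-e$ of them are used. We count the sets that contain them according to the anchor.
\begin{itemize}
\item The earlier stages have $2T$ anchors, so they account for at most $2T$ sets.
\item An $\rH$-good of a later stage has budget below $\lambda_u$ for both types, so it accounts for none.
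\item By~\eqref{eq:strong}, an $\rH$-good of stage $u$ can account for one only in a set labeled with the strong type. By Lemma~\ref{lem:balance}, there are at most $\frac34K_u$ such sets.
\end{itemize}
The remaining sets are $\rL\rR\rP$ sets whose $\rL$-good belongs to $u$ or a later stage, so their pairs are $u$-long. There are at least $K_u/4-e\ge K_u/5$ of them, since $K_u\ge D\ge20e$. This holds for every stage, so the pairs of the $\rL\rR\rP$ sets of $\cF$ contradict Lemma~\ref{lem:line}. \qed

\subsection{Proof of Theorem~\ref{thm:bp}}

Given an integer $c\ge1$, let $e=\lceil2c/\rho\rceil$ and take the construction above with $d=(16D)^{D^2}$. Keep the $\rL$-goods and $\rR$-goods and, from each stage $u$, half of the long and half of the short $\rP$-goods. This leaves $3N$ items, on which both types have the same score $\sigma$. Give item $g$ the size $\omega(g)-\eta\sigma(g)$, where $\eta>0$ is rational and $\eta\sum_g|\sigma(g)|<\rho$. All sizes lie in $(\frac14,\frac12)$, and every valid $\rL\rR\rP$ set fits in a bin.

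Give weight $\frac12$ to each $\rL\rR\rP$ set of the two partitions in Appendix~\ref{app:partitions}. The total weight is $N$, and each $\rL$-good and $\rR$-good is covered once. At each stage $u$, one partition uses $K_u$ long $\rP$-goods on the line and the other uses $K_u$ short ones. Spreading the weight of each set evenly over the $K_u/2$ retained copies of its $\rP$-good covers every copy once. So the LP value is at most $N$.

Suppose that the items fit in $N+c$ bins, some possibly empty. Their total role weight is $N$. As in the proof of Theorem~\ref{thm:main}(iii), at least $N-e$ bins are valid $\rL\rR\rP$ sets. These miss at most $e$ items of each role. Fix a stage $u$ and define $T$ as above. There are now $T+K_u/2$ $\rP$-goods of length at least $5\lambda_u$, and only $T$ $\rL$-goods in earlier stages. So at least $K_u/2-e\ge K_u/5$ pairs are $u$-long, for every $u$. This contradicts Lemma~\ref{lem:line}. Finally, \eqref{eq:size} gives $\log N=O(c^2\log(2c))$, so $c=\Omega(\sqrt{\log N/\log\log N})$. \qed

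\section{Material Omitted from Section~\ref{sec:upper}}\label{app:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Remove the agents whose share is $0$; this only decreases $n$. Scale every other share to $1$ and cap the value of each good at $1$. Each agent's $d$ bundles are still worth at least $1$, so $v_i(M)\ge d$. By Lemma~\ref{lem:order}, we may assume that the instance is ordered with $M=[m]$.

A \emph{selection} gives each agent a probability distribution over her $d$ bundles and the empty set. Its \emph{load} at $k$ is the expected value of $\sum_i|S_i\cap[k]|$, where $S_i$ is the set drawn by agent $i$. Its \emph{loss} is the expected number of agents who draw the empty set. Start with the uniform distributions over the $d$ bundles. The loss is $0$ and the load at $k$ is at most $nk/d$.

\paragraph{Rounding.}
Let $\delta=8\ln(q+1)$. Call an agent \emph{undecided} if her distribution is not a point mass. Suppose that $a\ge2\delta$ agents are undecided, and let $F(k)$ be their contribution to the load. We show how to halve $a$ without increasing any load, while adding at most $2\delta$ to the loss.

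First go through the nonempty bundles of the undecided agents in increasing order of their first good. Move probability from them to the empty set until a total of $\delta$ has been moved or none is left. Then multiply the remaining probabilities of these bundles by $1-\delta/a$, again moving the difference to the empty set. The loss grows by at most $2\delta$. Let $G(k)\le aq$ be the new contribution of these $a$ agents. If $G(k)>0$, then the first step moved $\delta$ from bundles that meet $[k]$. So $G(k)\le(1-\delta/a)(F(k)-\delta)$, which implies
\begin{equation}\label{eq:slack}
(1+\delta/a)\,(a+G(k))\le a+F(k).
\end{equation}

Put all indices with $G(k)=0$ in one group, and group the others by the value of $\lfloor\log_{1+\delta/a}(1+G(k)/a)\rfloor$. Since $\ln(1+\delta/a)\ge\delta/(2a)$, there are at most $2+a/4$ groups. Call the largest index of each group a \emph{checkpoint}. Consider the polytope of distributions for the $a$ agents that keep their current contribution to the loss and to the load at every checkpoint, and move to a vertex of it. The polytope is defined by nonnegativity and at most $a+3+a/4$ equations, so the vertex has at most that many positive entries. Hence at most $3+a/4\le a/2$ agents remain undecided.

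At an index $k$ whose group has checkpoint $k'$, the contribution of the $a$ agents is now at most $G(k')$. If $G(k)=0$, this is $0$. Otherwise $a+G(k')\le(1+\delta/a)(a+G(k))$, so $G(k')\le F(k)$ by~\eqref{eq:slack}. Thus no load has increased.

After at most $\log_2n$ rounds, fewer than $2\delta$ agents are undecided. Give them the empty set. Every agent now selects a single set, the load at each $k$ is at most $nk/d$, and at most $2\delta\log_2(2n)\le(d-n)/2$ agents select the empty set.

\paragraph{Allocating the goods.}
List the goods of the selected bundles, with multiplicity, as $g_1\le g_2\le\cdots$. The load bound gives $j\le ng_j/d$, so $\lceil jd/n\rceil\le g_j$. Give the agent who requested $g_j$ the good $\lceil jd/n\rceil$ instead. These goods are distinct, and every agent with a nonempty selection receives value at least $1$.

The set $Z$ of unused goods satisfies $|Z\cap[k]|\ge(1-n/d)k$ for all $k$. Since the instance is ordered, summation by parts gives $v_i(Z)\ge(1-n/d)v_i(M)\ge d-n$ for every $i$. Serve the remaining agents by bag-filling: add goods from $Z$ to a bag until one of them values it at least $1$, give it to her, and repeat. Each bag is worth less than $2$ to every waiting agent, and at most $(d-n)/2$ agents are waiting. So all of them are served. Any goods left over may be assigned arbitrarily.
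\end{proof}

\end{document}
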